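\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{conj}{Conjecture}

\begin{document}

\title{Galois sections of Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \ge 4$, we prove that each locally geometric section of the fundamental group of the Fermat curve
$$
x^n+y^n=z^n
$$
over $\Q$ comes from a rational point. This is the local-to-global half of Grothendieck's section conjecture for these curves. We obtain the same conclusion for Fermat quotient curves of prime exponent and for some other superelliptic curves. The birational section conjecture follows for all of them.
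\end{abstract}

\maketitle

\section{Introduction}

In a letter to Faltings of 1983, Grothendieck \cite{Gro} proposed that the rational points of a curve of genus at least $2$ can be read off from its fundamental group. Throughout, a \emph{curve} is smooth, projective and geometrically connected over $\Q$, and an affine equation stands for its smooth projective model. Write $G_\Q=\Gal(\overline{\Q}/\Q)$. Every curve $X$ gives rise to an exact sequence
\begin{equation}\label{eq:seq}
1 \longrightarrow \pi_1(X_{\overline{\Q}}) \longrightarrow \pi_1(X) \longrightarrow G_\Q \longrightarrow 1 .
\end{equation}
A \emph{section} of $X$ is a continuous splitting of \eqref{eq:seq}. A point of $X(\Q)$ determines a section up to conjugation by $\pi_1(X_{\overline{\Q}})$, and such sections are called \emph{geometric}. In genus at least $2$, distinct points give distinct classes, and the section conjecture asserts that every section is geometric. We refer to Stix \cite{StixBook} for background.

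The problem has a local half and a global half. For a place $v$ of $\Q$, let $G_v \subset G_\Q$ be a decomposition group. A section $s$ is called a \emph{Selmer section}, or \emph{locally geometric}, if for every $v$ its restriction to $G_v$ comes from a point $P_v \in X(\Q_v)$. At the real place this is known to be automatic, and the $p$-adic section conjecture says that it is automatic at the finite places too. The global half is the following statement.

\begin{conj}[Selmer section conjecture]
Every Selmer section of a curve of genus at least $2$ is geometric.
\end{conj}

Work of Stoll \cite{Stoll} (see also Harari and Stix \cite{HS}) yields this conjecture when the Jacobian has a non-zero quotient with finite Mordell--Weil and Tate--Shafarevich groups, as happens for $X_0(N)$. For general $X$, Betts and Stix \cite{BeSt} showed that at each finite place only finitely many points $P_v$ can occur, and Betts, Kumpitsch and L\"udtke \cite{BKL} derived the conjecture from a conjecture of Kim.

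The Fermat curves are a natural test case, and the Galois action on their homology has been studied with such obstructions in mind \cite{DPSW}. Their rational points are known by the theorem of Wiles \cite{Wiles,TW}, but this does not tell us whether there are further sections. Nor is Stoll's criterion known to apply to all of them. For primes $\ell \ge 11$, Gross and Rohrlich \cite{GR} found points of infinite order on most factors of the Fermat Jacobian of exponent $\ell$, and we know of no argument producing a factor of rank zero for every $\ell$.

In this note we prove the conjecture for every Fermat curve. We say that $X$ \emph{dominates} $C$ if there is a non-constant morphism $X \to C$ over $\Q$.

\begin{thm}\label{thm:fermat}
Let $X$ be a curve of genus at least $2$ which dominates the Fermat curve $x^n+y^n=z^n$ for some $n \ge 3$. Then every Selmer section of $X$ is geometric.
\end{thm}

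Together with Fermat's Last Theorem, this shows that the Fermat curve of degree $n \ge 4$ has exactly three classes of Selmer sections if $n$ is odd, and exactly four if $n$ is even. The method applies to several other classical families.

\begin{thm}\label{thm:others}
Let $\ell \ge 5$ be prime, and let $X$ be a curve dominating one of the following curves:
\begin{enumerate}
\item[(i)] $y^\ell=2^e x^a(1-x)^b$, where $e \ge 0$, $a,b \ge 1$ and $\ell \nmid ab(a+b)$;
\item[(ii)] $y^3=x^\ell+1$;
\item[(iii)] $y^\ell=x(x+1)\cdots(x+k-1)$, where $k \ge 3$ and $\log \ell \ge 3^k$.
\end{enumerate}
Then every Selmer section of $X$ is geometric.
\end{thm}

Case (i) contains all the Fermat quotient curves of exponent $\ell$, including those whose Jacobian is simple of positive rank. Taking $e=2$ and $a=b=1$, it also covers $y^2=x^\ell+1$ and D\'enes' curve $x^\ell+y^\ell=2z^\ell$. Both theorems are unconditional. We do not address the local half of the problem: for these curves, the full section conjecture is reduced to the $p$-adic one.

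The proofs follow the approach of Frey and Serre \cite{Serre} to Fermat's equation, with no rational point at hand and hence with no elliptic curve over $\Q$. The idea of applying Serre's modularity conjecture to adelic points which survive descent is due to Helm and Voloch \cite{HV}, who used it to study $S$-integral points; see also Stix \cite{StixBir}. In our setting the points $P_v$ may meet the cusps at infinitely many primes. We therefore work with a single mod $\ell$ representation, which does not detect these primes, and show that its image is small. At this stage the classical argument invokes theorems of Mazur \cite{Mazur} or of Darmon and Merel \cite{DM} on elliptic curves over $\Q$. We instead lift the section to an \'etale cover of $X$ which dominates a modular curve, and apply Stoll's theorem to the quotients of rank zero that underlie their work.

\section{A Frey Representation Attached to a Section}

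Let $X$ be a curve of genus at least $2$ with function field $K$, and let $\ell \ge 5$ be prime. We identify $\pi_1(X)$ with $\Gal(M/K)$, where $M$ is the maximal extension of $K$ unramified at all closed points of $X$. Quadratic characters and twists are allowed to be trivial.

Call an elliptic curve \emph{$\ell$-good} at a normalized discrete valuation $v$ if either it has good reduction at $v$, or $v(j)$ is negative and divisible by $\ell$. In the second case it becomes, over the completion, a quadratic twist of a Tate curve whose parameter has valuation divisible by $\ell$. If the residue characteristic is not $\ell$, the $\ell$-torsion of this Tate curve is unramified.

For the rest of this section, let $E/K$ be an elliptic curve with non-constant $j$-invariant which is $\ell$-good at every closed point of $X$. Let $U \subset X$ be the complement of the poles of $j$. Then $E$ extends to an elliptic scheme over $U$, with fibres $E_P$. Inertia at each closed point of $X$ acts on $E[\ell]$ through $\pm 1$, so we obtain a homomorphism
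\[
\rho \; : \; \pi_1(X) \longrightarrow \GL_2(\F_\ell)/\{\pm 1\}.
\]
Let $s$ be a Selmer section of $X$, with local points $P_v$.

\begin{lem}\label{lem:lift}
The homomorphism $\rho \circ s$ lifts to a continuous representation $\rb : G_\Q \to \GL_2(\F_\ell)$ whose determinant is the mod $\ell$ cyclotomic character. For each prime $q$, and each $P \in U(\Q_q)$ sufficiently close to $P_q$, the restriction $\rb|_{G_q}$ is isomorphic to a quadratic twist of $E_P[\ell]$.
\end{lem}

\begin{proof}
The homomorphism $\rho$ defines a finite \'etale torsor over the whole of $X$. Its fibre at $P_v$ is classified by $(\rho \circ s)|_{G_v}$. By Krasner's lemma, or by continuity of roots at the real place, the isomorphism class of the fibre is a locally constant function on $X(\Q_v)$. Moreover $U(\Q_v)$ is dense in $X(\Q_v)$. For $P \in U(\Q_v)$ close to $P_v$, it follows that $(\rho \circ s)|_{G_v}$ is conjugate to the action of $G_v$ on $E_P[\ell]$, taken modulo $\pm 1$.

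In particular, $\rho \circ s$ lifts to $\GL_2(\F_\ell)$ locally at every place. The obstruction to a global lift lies in $H^2(G_\Q,\{\pm 1\})=\Br(\Q)[2]$. Being locally trivial everywhere, it vanishes. Two lifts of the same homomorphism differ by a quadratic character, which gives the local assertion. Finally, the determinant factors through $\GL_2(\F_\ell)/\{\pm 1\}$, and $\det \rho$ is cyclotomic by the Weil pairing.
\end{proof}

For each prime $q$, choose a point $P_q' \in U(\Q_q)$ as in Lemma~\ref{lem:lift}, and write $E_q$ for the fibre of $E$ at $P'_q$. We may take $P'_q$ as close to $P_q$ as we please, and outside any given finite set.

\begin{lem}\label{lem:modular}
Let $S$ be a finite set of primes, not containing $\ell$, such that $E_q$ is $\ell$-good for every prime $q \notin S$. For $q \in S$, let $f_q$ be the least conductor exponent of a quadratic twist of $E_q$, and put $N=\prod_{q \in S} q^{f_q}$. Then the lift $\rb$ can be chosen so that
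\begin{enumerate}
\item[(a)] $\rb$ is either reducible over $\F_\ell$, or arises from a newform of weight $2$, trivial character and level dividing $N$;
\item[(b)] if $p \notin S \cup \{\ell\}$ is a prime with $v_p(j(E_p))<0$, then $\rb$ is unramified at $p$ and $\tr \rb(\Frob_p)=\pm(p+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Define a quadratic twist $E_q^*$ of $E_q$ as follows. For $q \in S$, take one with conductor exponent $f_q$. For $q \notin S$, take $E_q$ itself if it has good reduction, and the Tate curve with the same $j$-invariant otherwise. By Lemma~\ref{lem:lift},
\[
\rb|_{G_q} \cong E_q^*[\ell] \otimes \eta_q
\]
for a quadratic character $\eta_q$ of $G_q$. For almost all $q$, both $\rb$ and $E_q^*[\ell]$ are unramified, and hence so is $\eta_q$. By class field theory, the restrictions of the $\eta_q$ to inertia define a quadratic character of $\prod_q \Z_q^\times \cong \Gal(\Q^{\mathrm{ab}}/\Q)$. After twisting $\rb$ by this character, we may suppose that every $\eta_q$ is unramified. The $\ell$-torsion of a Tate curve is an extension of $\Z/\ell\Z$ by $\mu_\ell$, so (b) follows.

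The prime-to-$\ell$ conductor of $\rb$ now divides $N$. The curve $E_\ell^*$ is semistable, and the valuation of its minimal discriminant is divisible by $\ell$. Hence $\rb$ has Serre weight $2$, by \cite[\S 2.9, Proposition 5]{Serre}.

Suppose that $\rb$ is irreducible over $\F_\ell$. Its determinant is cyclotomic, so it is odd, and therefore absolutely irreducible. Serre's conjecture, proved by Khare and Wintenberger \cite{KW} with work of Kisin \cite{Kisin}, states that for $\ell \ge 5$ such a representation arises from a cuspidal eigenform with the weight, level and character attached to it in \cite{Serre}. Here the character is trivial, and (a) follows.
\end{proof}

\section{Quotients of Rank Zero}

We say that a curve has \emph{property} (F) if it admits a non-constant morphism to an abelian variety over $\Q$ whose Mordell--Weil and Tate--Shafarevich groups are finite. This property passes to dominating curves. By a theorem of Stoll \cite[Theorem 8.6]{Stoll}, if a curve with property (F) has an adelic point which survives every torsor under a finite \'etale group scheme, then it has a rational point.

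A \emph{neighbourhood} of a section $s$ of $X$ is the finite \'etale cover $Y \to X$ corresponding to an open subgroup of $\pi_1(X)$ which contains $s(G_\Q)$. This subgroup surjects onto $G_\Q$, so $Y$ is again a curve in our sense. The next lemma combines Stoll's theorem with the limit argument of Tamagawa \cite{Tam}; compare \cite{HS}.

\begin{lem}\label{lem:limit}
A Selmer section which has a neighbourhood with property \textup{(F)} is geometric.
\end{lem}

\begin{proof}
Let $Y_1$ be such a neighbourhood of $s$. Extend it to a tower $\cdots \to Y_2 \to Y_1$ of neighbourhoods with $\bigcap_i \pi_1(Y_i)=s(G_\Q)$. Each $Y_i$ has property (F), so each set $Y_i(\Q)$ is finite.

For every place $v$, the group $s(G_v)$ fixes a point of the universal cover lying above $P_v$. The image of this point in $Y_i$ is defined over $\Q_v$, and so $s$ is a Selmer section of $Y_i$. A torsor over $Y_i$ under a finite \'etale $\Q$-group scheme $\Gamma$ has a class in $H^1(\pi_1(Y_i),\Gamma(\overline{\Q}))$. Its pull-back by $s$ is a class in $H^1(G_\Q,\Gamma(\overline{\Q}))$ whose localizations are the fibres of the torsor at the local points. Our adelic point of $Y_i$ thus survives every such torsor, and $Y_i(\Q) \ne \emptyset$ by Stoll's theorem.

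The inverse limit of the sets $Y_i(\Q)$ is therefore non-empty. An element of it is a place of the fixed field of $s(G_\Q)$ in $M$, with residue field $\Q$, lying above some $P \in X(\Q)$. Extend this place to $M$. Its stabilizer in $s(G_\Q)$ surjects onto $G_\Q$, and so equals $s(G_\Q)$. Hence $s(G_\Q)$ is a decomposition group of $P$, as required.
\end{proof}

Let $X_{\mathrm{s}}^+(\ell)$ and $X_{\mathrm{ns}}^+(\ell)$ be the modular curves attached to the normalizers of the split and non-split Cartan subgroups of $\GL_2(\F_\ell)$. Products of modular curves below are normalized fibre products over the $j$-line.

\begin{lem}\label{lem:rankzero}
Let $\ell \ge 5$ be prime. The following curves have property \textup{(F)}:
\begin{enumerate}
\item[(a)] $X_0(N)$ whenever its genus is positive, and in particular for $N=3\ell$, $4\ell$, $27$ and $32$;
\item[(b)] $X_0(r) \times X_{\mathrm{s}}^+(\ell)$ for $r=3$ and $4$;
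\item[(c)] $X_0(r) \times X_{\mathrm{ns}}^+(\ell)$ for $r=2$ and $3$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are known, and we recall why they hold. Let $g$ be a newform of weight $2$ and trivial character with $L(g,1) \ne 0$. By Kolyvagin and Logachev \cite{KL}, together with \cite{BFH,MM}, the associated abelian variety $A_g$ has finite Mordell--Weil and Tate--Shafarevich groups. A curve admits a non-constant morphism to each non-zero isogeny factor of its Jacobian. It is thus enough to find such a factor $A_g$ in each case.

For (a), which is contained in \cite[Corollary 8.8]{Stoll}, the divisor $(0)-(\infty)$ is not principal. By Abel's theorem, some cusp form of weight $2$ on $\Gamma_0(N)$ has non-zero integral from $0$ to $i\infty$. This form is a combination of forms $g(d\tau)$ with $g$ a newform of level dividing $N$, so one of these newforms has $L(g,1) \ne 0$. The genus of $X_0(N)$ is zero only for $N \le 10$ and $N=12,13,16,18,25$.

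The curve in (b) is isomorphic to $X_0(r\ell^2)/w_{\ell^2}$. Take $g$ as in (a), of level dividing $r\ell$. Viewed at level $r\ell^2$, the form $g|w_{\ell^2}$ is a multiple of $g(\ell\tau)$ or $g(\ell^2\tau)$. The invariant form $g+g|w_{\ell^2}$ therefore has first Fourier coefficient $1$, and $A_g$ is an isogeny factor of the Jacobian.

Part (c) is due to Darmon and Merel \cite[\S\S 6--7]{DM}. Using Chen's isogeny \cite{Chen}, they identify the Jacobian up to isogeny with the $\ell$-new part of the Jacobian of $X_0(r\ell^2)/w_{\ell^2}$. They then prove that its winding quotient is non-zero, that is, that it has a factor $A_g$ with $L(g,1) \ne 0$.
\end{proof}

\begin{lem}\label{lem:small}
Let $E$, $s$ and $\rb$ be as in Lemma~\ref{lem:lift}. Suppose that $E(K)$ contains either a point of order $3$ or the full $2$-torsion. If the image of $\rb$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup, then $s$ is geometric.
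\end{lem}

\begin{proof}
A curve with full $2$-torsion is $2$-isogenous to one with a rational cyclic subgroup of order $4$, and this isogeny does not change the $\ell$-torsion. We may thus suppose that $E$ has a $K$-rational cyclic subgroup of order $r \in \{3,4\}$.

Let $H$ be the Borel subgroup or Cartan normalizer in question; it contains $-1$. The open subgroup $\rho^{-1}(H/\{\pm 1\})$ of $\pi_1(X)$ contains $s(G_\Q)$, and so defines a neighbourhood $Y$ of $s$. The absolute Galois group of $\Q(Y)$ acts on $E[\ell]$ through $H$. As $j(E)$ is non-constant, $Y$ dominates one of
\[
X_0(r\ell), \qquad X_0(r) \times X_{\mathrm{s}}^+(\ell), \qquad X_0(r) \times X_{\mathrm{ns}}^+(\ell).
\]
By Lemma~\ref{lem:rankzero}, using the map $X_0(4) \to X_0(2)$ if necessary, $Y$ has property (F). We conclude by Lemma~\ref{lem:limit}.
\end{proof}

\section{Proof of Theorem~\ref{thm:fermat}}\label{sec:fermat}

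We shall use the Legendre curve
\[
L_\lambda \; : \; W^2=T(T-1)(T-\lambda), \qquad
j(L_\lambda)=\frac{2^8(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}.
\]
Given a discrete valuation $v$, put $m=\max\{v(\lambda),\, v(1-\lambda),\, -v(\lambda)\} \ge 0$. If $m=0$ and $v(2)=0$, then $L_\lambda$ has good reduction. If $m>0$, then
\begin{equation}\label{eq:vj}
v(j(L_\lambda))=8v(2)-2m.
\end{equation}
In particular, $L_\lambda$ is $\ell$-good at $v$ provided that $v(2)=0$ and
\begin{equation}\label{eq:div}
v(\lambda) \equiv v(1-\lambda) \equiv 0 \pmod{\ell}.
\end{equation}

Now let $X$ be as in Theorem~\ref{thm:fermat}, and let $s$ be a Selmer section of $X$. If $3 \mid n$, then $X$ dominates $x^3+y^3=1$, which is isomorphic to $X_0(27)$. If $4 \mid n$, then $X$ dominates $y^2=1-x^4$, which is isomorphic to $X_0(32)$. In both cases Lemmas~\ref{lem:limit} and~\ref{lem:rankzero} apply to $X$ itself.

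We may therefore suppose that $n$ has a prime factor $\ell \ge 5$. Put
\[
\lambda=(x/z)^n \in K, \qquad \text{so that} \qquad 1-\lambda=(y/z)^n,
\]
and take $E=L_\lambda$. Condition \eqref{eq:div} holds at every closed point of $X$, so Lemma~\ref{lem:lift} applies. For each prime $q$, both $\lambda(P_q')$ and $1-\lambda(P_q')$ are $\ell$-th powers in $\Q_q^\times$. Hence $E_q$ is $\ell$-good for every odd $q$.

At $q=2$, the numbers $\lambda(P_2')$ and $1-\lambda(P_2')$ cannot both be units, since the residue field is $\F_2$. Thus $m \ge \ell \ge 5$, and \eqref{eq:vj} gives $v_2(j(E_2))<0$. A quadratic twist of $E_2$ is then a Tate curve, so $f_2 \le 1$.

We apply Lemma~\ref{lem:modular} with $S=\{2\}$. There are no newforms of weight $2$ and level $1$ or $2$, so $\rb$ is reducible. By the Borel case of Lemma~\ref{lem:small}, the section $s$ is geometric. \qed

\section{Proof of Theorem~\ref{thm:others}}

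Each of the curves (i)--(iii) has genus at least $2$, and hence so does $X$. Fix a Selmer section $s$ of $X$. We regard $x$ and $y$ as elements of $K$, and choose the points $P_q'$ away from their zeros and poles.

We need one more fact about the Legendre curve. Let $\lambda \in \Q_2 \setminus \{0,1\}$. After scaling and translating the roots $0$, $1$, $\lambda$, we see that $L_\lambda$ is a quadratic twist of $W^2=T(T-A)(T+B)$, where $A,B \in \Z_2$, with $A \equiv -1 \pmod 4$ and $B$ even. By the calculation of Diamond and Kramer \cite{DK}, the latter curve has conductor exponent at most $5$. Thus $f_2 \le 5$ whenever $E$ is a Legendre curve.

\subsection*{Case (i)}
Take $E=L_\lambda$ with $\lambda=x$. Let $v$ be either the order at a closed point of $X$, or the $q$-adic valuation of the value at $P_q'$ for an odd prime $q$. According as $v(x)>0$, $v(1-x)>0$ or $v(x)<0$, we have
\[
\ell v(y)=a\,v(x), \qquad \ell v(y)=b\,v(1-x) \qquad \text{or} \qquad \ell v(y)=(a+b)\,v(x).
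\]
Otherwise $v(x)=v(1-x)=0$. So \eqref{eq:div} always holds, and Lemma~\ref{lem:modular} applies with $S=\{2\}$ and $N \mid 32$.

The only newform of weight $2$, trivial character and level dividing $32$ belongs to the elliptic curve $X_0(32)$, which has complex multiplication by $\Z[\sqrt{-1}]$. Hence $\rb$ is either reducible or isomorphic to the $\ell$-torsion of this curve. In the second case its image lies in the normalizer of a Cartan subgroup. Lemma~\ref{lem:small} shows that $s$ is geometric.

\subsection*{Case (ii)}
We use a Frey curve of signature $(\ell,\ell,3)$, as in \cite{DM}:
\[
E \; : \; W^2+3yTW+W=T^3, \qquad \Delta=27x^\ell, \qquad j=\frac{27y^3(9y^3-8)^3}{x^\ell}.
\]
The point $(0,0)$ has order $3$. Let $v$ be the order at a closed point of $X$, or the $q$-adic valuation of the value at $P'_q$ for a prime $q \ne 3$. If $v(x)=0$, then $v(y) \ge 0$ and the reduction is good. If $v(x)>0$, then $v(j)=-\ell v(x)$. If $v(x)<0$, then $v(j)=3\ell v(x)$. The curve is therefore $\ell$-good at $v$.

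Now take $q=3$. If $v(x)=0$, the model is integral with $v(\Delta)=3$, so $f_3 \le 3$. If $v(x)>0$, then $v(j)=3-\ell v(x)<0$, while if $v(x)<0$, then $v(j)=9+3\ell v(x)<0$. In these two cases $f_3 \le 1$. Lemma~\ref{lem:modular} thus applies with $S=\{3\}$ and $N \mid 27$. The only newform which can occur belongs to $X_0(27)$, which has complex multiplication by $\Z[(1+\sqrt{-3})/2]$. We conclude as in case (i).

\subsection*{Case (iii)}
Here the possible newforms are too numerous to list. We exclude them by the device that Bennett and Siksek \cite{BS} used for rational points on these curves: an auxiliary prime in $(k/2,k]$ at which the Frey curve degenerates but the representation is unramified. The three choices of $\lambda$ below correspond to their three ternary identities.

Note that $\ell>k$. Fix an odd prime $p$ with $k/2<p \le k$, and let $\xi \in \mathbb{P}^1(\F_p)$ be the reduction of $x(P_p)$. If $\xi \ne \infty$, then $\xi+i=0$ for either one or two indices $i \in \{0,\dots,k-1\}$. Define $\lambda \in K$ as follows.
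\begin{itemize}
\item If $\xi=\infty$, put $\lambda=-x$, so that $1-\lambda=x+1$.
\item If there is one such index $i$, choose $\epsilon=\pm 1$ with $0 \le i+\epsilon \le k-1$. Put $\lambda=-\epsilon(x+i)$, so that $1-\lambda=\epsilon(x+i+\epsilon)$.
\item If there are two such indices, $i$ and $i+p$, put
\[
\lambda=-\frac{(x+i)(x+i+p)}{p-1}, \quad \text{so that} \quad
1-\lambda=\frac{(x+i+1)(x+i+p-1)}{p-1}.
\]
\end{itemize}
Take $E=L_\lambda$. Let $v$ be the order at a closed point of $X$. If $v(x)<0$, then all the $v(x+i)$ equal $v(x)$, and $kv(x)=\ell v(y)$. If $v(x) \ge 0$, then at most one of the $v(x+i)$ is non-zero, and their sum is $\ell v(y)$. Either way $\ell$ divides every $v(x+i)$, so \eqref{eq:div} holds and Lemma~\ref{lem:lift} applies. The same reasoning, applied to $q$-adic valuations at $P_q'$, shows that $E_q$ is $\ell$-good for every prime $q>k$.

Choose $P_p'$ so close to $P_p$ that $x(P_p')$ also reduces to $\xi$, and let $v$ be the $p$-adic valuation of the value at $P_p'$. If $\xi=\infty$, then $v(\lambda)=v(x)$ is negative and divisible by $\ell$. Otherwise $\lambda$ is, up to a $p$-adic unit, the product of those $x+i$ which are not units, so $v(\lambda)=\ell v(y)>0$. In every case $E_p$ is $\ell$-good and $v_p(j(E_p))<0$.

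Let $S$ be the set of primes $q \le k$ other than $p$. We have $f_2 \le 5$. For odd $q$, the curve $E_q$ has good or potentially multiplicative reduction, so $f_q \le 1$. The product of the primes up to $k$ is less than $3^k$, by Hanson \cite{Hanson}. Lemma~\ref{lem:modular} therefore applies with
\[
N<16 \cdot 3^k/p.
\]

Suppose that $\rb$ is irreducible. It then arises from a newform $g$ of level $N' \mid N$. Let $c_p$ be the $p$-th coefficient of $g$, and let $d$ be the degree of its coefficient field. By Lemma~\ref{lem:modular}(b), the prime $\ell$ divides the norm of $p+1 \pm c_p$ for one choice of sign. All conjugates of $c_p$ have absolute value at most $2\sqrt{p}$, so this norm is non-zero and $\ell \le (1+\sqrt{p})^{2d}$. Martin \cite{Martin} proved that the space of weight $2$ newforms on $\Gamma_0(N')$ has dimension at most $(N'+1)/12$, and this bounds $d$. Since $\log(1+\sqrt{p})<0.34\,p$ for $p \ge 3$, we obtain
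\[
\log \ell \le \frac{N+1}{6}\log(1+\sqrt{p}) < \frac{0.34\,(16 \cdot 3^k+p)}{6} < 3^k,
\]
contrary to hypothesis. Hence $\rb$ is reducible, and $s$ is geometric by Lemma~\ref{lem:small}. \qed

\section{Concluding remarks}

Let $X$ be as in Theorem~\ref{thm:fermat} or Theorem~\ref{thm:others}. We record two consequences.

First, finite descent cuts out exactly the rational points of $X$. Indeed, Harari and Stix \cite{HS} showed that an adelic point $(P_v)$ which survives all torsors under finite \'etale group schemes is the family of local points of some section. That section comes from a point $P \in X(\Q)$. A local section determines its point at a finite place, and its connected component at the real place \cite{StixBook}. Hence $P_v=P$ for all finite $v$, and $P_\infty$ lies on the real component of $P$. In the terminology of \cite{Stoll}, the curve $X$ is excellent with respect to all coverings.

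Second, the birational section conjecture holds for $X$, with no local hypothesis: the image of every section $\sigma$ of $\Gal(\overline{K}/K) \to G_\Q$ lies in a decomposition group of a rational point. To see this, write the fixed field of $\sigma(G_\Q)$ as the union of the function fields of a tower of curves $Y_i$ dominating $X$. Each $Y_i$ inherits a section from $\sigma$, and by a theorem of Koenigsmann \cite{Koe} (see also \cite{StixBir}) a section obtained in this way is Selmer. Our theorems apply to $Y_i$, so $Y_i(\Q)$ is non-empty, and it is finite by Faltings' theorem. The last paragraph of the proof of Lemma~\ref{lem:limit}, with $\overline{K}$ in place of $M$, now shows that $\sigma(G_\Q)$ fixes a place above a rational point of $X$.

\begin{thebibliography}{99}

\bibitem{BS} M. A. Bennett and S. Siksek, \emph{Rational points on Erd\H{o}s--Selfridge superelliptic curves}, Compos. Math. \textbf{152} (2016), 2249--2254.

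\bibitem{BKL} L. A. Betts, T. Kumpitsch and M. L\"udtke, \emph{Chabauty--Kim and the section conjecture for locally geometric sections}, arXiv:2305.09462.

\bibitem{BeSt} L. A. Betts and J. Stix, \emph{Galois sections and $p$-adic period mappings}, Ann. of Math. \textbf{201} (2025), 79--166.

\bibitem{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.

\bibitem{Chen} I. Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. \textbf{77} (1998), 1--38.

\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. \textbf{490} (1997), 81--100.

\bibitem{DPSW} R. Davis, R. Pries, V. Stojanoska and K. Wickelgren, \emph{Galois action on the homology of Fermat curves}, in Directions in Number Theory, Springer, 2016, 57--86.

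\bibitem{DK} F. Diamond and K. Kramer, \emph{Modularity of a family of elliptic curves}, Math. Res. Lett. \textbf{2} (1995), 299--304.

\bibitem{GR} B. H. Gross and D. E. Rohrlich, \emph{Some results on the Mordell--Weil group of the Jacobian of the Fermat curve}, Invent. Math. \textbf{44} (1978), 201--224.

\bibitem{Gro} A. Grothendieck, \emph{Brief an G. Faltings}, in Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. \textbf{242}, 1997, 49--58.

\bibitem{Hanson} D. Hanson, \emph{On the product of the primes}, Canad. Math. Bull. \textbf{15} (1972), 33--37.

\bibitem{HS} D. Harari and J. Stix, \emph{Finite descent obstruction and fundamental groups}, in The Arithmetic of Fundamental Groups (PIA 2010), Springer, 2012, 147--166.

\bibitem{HV} D. Helm and J. F. Voloch, \emph{Finite descent obstruction on curves and modularity}, Bull. Lond. Math. Soc. \textbf{43} (2011), 805--810.

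\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture} (I), (II), Invent. Math. \textbf{178} (2009), 485--504 and 505--586.

\bibitem{Kisin} M. Kisin, \emph{Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. \textbf{178} (2009), 587--634.

\bibitem{Koe} J. Koenigsmann, \emph{On the `section conjecture' in anabelian geometry}, J. Reine Angew. Math. \textbf{588} (2005), 221--235.

\bibitem{KL} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.

\bibitem{Martin} G. Martin, \emph{Dimensions of the spaces of cusp forms and newforms on $\Gamma_0(N)$ and $\Gamma_1(N)$}, J. Number Theory \textbf{112} (2005), 298--331.

\bibitem{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

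\bibitem{MM} M. R. Murty and V. K. Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. \textbf{133} (1991), 447--475.

\bibitem{Serre} J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de $\Gal(\overline{\Q}/\Q)$}, Duke Math. J. \textbf{54} (1987), 179--230.

\bibitem{StixBook} J. Stix, \emph{Rational Points and Arithmetic of Fundamental Groups}, Lecture Notes in Math. \textbf{2054}, Springer, 2013.

\bibitem{StixBir} J. Stix, \emph{On the birational section conjecture with local conditions}, Invent. Math. \textbf{199} (2015), 239--265.

\bibitem{Stoll} M. Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory \textbf{1} (2007), 349--391.

\bibitem{Tam} A. Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997), 135--194.

\bibitem{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995), 553--572.

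\bibitem{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. \textbf{141} (1995), 443--551.

\end{thebibliography}

\end{document}
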